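\documentclass[preprint,amsmath,amssymb]{revtex4}
\usepackage{bm}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\D}{\mathcal D}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Exact moving solitons without instability in the discrete nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moving solitary waves of the cubic discrete nonlinear Schr\"odinger equation are studied in the dark region, where plane waves are modulationally stable. We prove that every plane wave in this region, with three possible exceptions, carries a continuous family of exact travelling solitons that approach it exponentially. Above an explicit density they are dark or antidark pulses, and below it they are wave packets. When the background satisfies the Landau criterion, the pulses are proved to be stable for all times and asymptotically stable under arbitrary small perturbations of finite energy. Moving lattice solitons are therefore not, in general, a signature of instability.
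\end{abstract}
\maketitle

\section{Introduction}

The cubic discrete nonlinear Schr\"odinger equation (DNLSE) is the standard model of a Bose--Einstein condensate in a deep optical lattice \cite{TS} and of light in a waveguide array. A basic question for transport in these systems is whether a localized excitation can move along the lattice without decaying.

Ar\'evalo \cite{Arevalo} derived approximate bright and dark solitons of small amplitude and interpreted them as a signature of modulation instability. He conjectured that moving solitons are unstable at every quasimomentum $k$, except perhaps $|k|=\pi/2$, with a strength proportional to their amplitude. The conjecture is aimed especially at the dark region, where plane waves are stable \cite{KP}.

Other work has treated bright solitons (normal forms \cite{PR}, radiative deceleration \cite{OB}, rigorous stability over long but finite times \cite{BF}) and standing dark solitons (oscillatory instabilities \cite{JK}, exponential asymptotics \cite{LKP}). Moving cores on resonant plane-wave backgrounds have been computed numerically \cite{GG}. The studies closest to ours are the formal reductions of the DNLSE on a background to the Korteweg--de Vries (KdV) equation \cite{KS,KSK,Dam}. The coefficients $\beta$, $\nu$ and the threshold $\rho_c$ used below already appear, in another normalization, in Ref.~\cite{Dam}. Such reductions do not decide whether a soliton survives on the lattice. We know of no published proof, for this equation, that exact moving solitons exist on a plane wave, or that any moving soliton is stable for all times.

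In the present study we prove both statements (Theorems~\ref{T1} and \ref{T2}). For the pulses we adapt the strategy of Friesecke and Pego \cite{FP} for Fermi--Pasta--Ulam chains, and Mizumachi's extension of it to the energy space \cite{Miz}. The one stability result that we quote is the linear theorem of Pego and Weinstein for KdV \cite{PW}. The wave packets arise by the mechanism of Ref.~\cite{IP}, and we construct them by a frequency splitting known from water waves \cite{Groves}.

Two facts specific to the DNLSE make these methods apply. A concavity property of the group velocity excludes all further resonances with phonons. Moreover, the effective nonlinearity of the wave packets is focusing for all parameter values, although the DNLSE itself is defocusing in the dark region.

\section{Exact solitons}

\subsection{The DNLSE}

The equation reads
\begin{equation}\label{dnls}
i\dot\psi_n+J(\psi_{n-1}+\psi_{n+1})-U|\psi_n|^2\psi_n=0 ,
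\end{equation}
and the dark region is $JU\cos k>0$. By conjugation, staggering and scaling we may take $J=U=1$ and $|k|<\pi/2$. The plane waves are $\sqrt\rho\,e^{i(kn-\omega t)}$, with $\rho>0$ and $\omega=\rho-2\cos k$. We fix $(k,\rho)$ and put
\begin{gather*}
p=\sin k,\quad m=\cos k,\quad s=\sqrt{2\rho m},\quad c_0=s+2p,\\
\beta=\frac{s^2+8ps-12m^2}{24s},\qquad \nu=3m-\frac{sp}{2m}.
\end{gather*}
Here $c_0$ is the sound velocity, and $\beta$ has the sign of $\rho-\rho_c$, where
\[
\rho_c=\frac{2}{\cos k}\Big(\sqrt{3+\sin^2k}-2\sin k\Big)^2 .
\]

Write $\psi_n=|\psi_n|e^{i(kn-\omega t+\theta_n)}$ and define a real sequence on $\frac12\mathbb Z$ by
\[
w(n)=|\psi_n|^2-\rho,\qquad w(n+\tfrac12)=\theta_{n+1}-\theta_n .
\]
Let $h(r,u,r')$ be the function
\[
\tfrac14\big[(\rho+r)^2+(\rho+r')^2\big]-2\sqrt{(\rho+r)(\rho+r')}\,\cos(k+u)
\]
minus its Taylor polynomial of degree one at the origin. Let $H(w)=\sum_n h\big(w(n),w(n+\frac12),w(n+1)\big)$. Equation (\ref{dnls}) becomes $\dot\theta_n=-H'(w)(n)$ together with
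\begin{equation}\label{ham}
\dot w=\D H'(w),\qquad (\D f)(x)=f(x-\tfrac12)-f(x+\tfrac12).
\end{equation}
The energy space is $\ell^2(\frac12\mathbb Z)$, with norm $\|\cdot\|$ and product $\langle\cdot,\cdot\rangle$. Since $\D$ is skew, $H$ is conserved. Small $\ell^2$ perturbations of $\psi$ give small $\ell^2$ perturbations of $w$.

We split $H'(w)=Lw+N(w)$ into linear and nonlinear parts. Fourier transforms are taken on the two sublattices separately, each with the factor $e^{-iQx}$. With
\[
\sigma=\sin(Q/2),\quad\gamma=\cos(Q/2),\quad\mu=\sqrt{s^2+4m^2\sigma^2},
\]
the symbols are
\[
\D=-2i\sigma K,\qquad K=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
L=\begin{pmatrix}\mu^2/s^2&2p\gamma\\2p\gamma&s^2\end{pmatrix}.
\]
The matrix $KL$ has eigenvalues $2p\gamma\pm\mu$ and eigenvectors $(s^2,\pm\mu)^T$. Its projections $\Pi_\pm(Q)$ are even, bounded and analytic in a strip around the real axis, and
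\[
\Pi_+(0)K=\bm e\bm e^T/(2s),\qquad \bm e=(s,1)^T .
\]
The phonon frequencies are
\[
\Omega_+(Q)=\Omega(Q)=2p\sin Q+2\sigma\mu,\qquad \Omega_-(Q)=\Omega(Q+2\pi),
\]
and $\Omega(Q)=c_0Q-\beta Q^3+O(Q^5)$. Below, $C$ denotes positive constants.

\begin{lemma}\label{L1}
(a) If $\beta>0$, then $c_0>0$ and $c_0-\Omega'(Q)\ge Q^2/C$ for $|Q|\le2\pi$.

(b) If $\beta<0$, the function $(2p\sin Q+2|\sigma|\mu)/Q$ attains its maximum $c_1$ over $Q>0$ at a single point $Q_1$. One has $Q_1<2\pi$, $c_1>\max(c_0,0)$ and $\beta_1:=-\Omega''(Q_1)/(2Q_1)>0$.
\end{lemma}

\noindent{\it Proof.} We have $\Omega'(Q)=G(\gamma)$, where
\[
G(\gamma)=2p(2\gamma^2-1)+2\gamma\mu-s^2\gamma/\mu,\qquad \mu^2=s^2+4m^2-4m^2\gamma^2 .
\]
By the binomial series, all terms of $G$ of degree above two are odd powers of $\gamma$ with negative coefficients. Thus $G'''<0$, and $G'$ is strictly concave on $[-1,1]$. Also
\[
G(1)=c_0,\qquad G(-1)=c_0-2s,\qquad G'(1)=24\beta .
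\]

(a) The set where $G'>0$ is an interval ending at $1$. Since $G(-1)<G(1)$, it follows that $c_0-G\ge(1-\gamma)/C$. As $\Omega'$ has mean zero, $c_0>0$.

(b) The expansion of $\Omega$ gives $c_1>c_0$, and $\Omega(\pi)>0$ gives $c_1>0$. The numerator is $2\pi$-periodic and vanishes at $2\pi$, so the maximum is attained in $(0,2\pi)$ and only there. On this interval $W=c_1Q-\Omega\ge0$ and $W''=\sigma G'(\gamma)/2$.

Suppose that $W''$ vanishes at a zero of $W$. Then so does $W'''$, so $G'$ has a double zero and is negative elsewhere. This makes $W$ strictly concave, which is impossible. All zeros of $W$ therefore lie in the interval where $W''>0$, so there is only one. \hfill$\square$

\subsection{Soliton solutions}

By a soliton we mean an exact solution of Eq.~(\ref{dnls}) of the form
\begin{equation}\label{sol}
\psi_n(t)=\sqrt{\rho+R(n-ct)}\;e^{i[kn-\omega t+\Theta(n-ct)]},\qquad c\ne0,
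\end{equation}
where $R\not\equiv0$ and $\Theta'$ decay exponentially at both infinities.

\begin{theorem}\label{T1}
For every sufficiently small $\epsilon>0$ the following solitons exist.

(a) If $\rho>\rho_c$ and $\nu\ne0$, there is a soliton with $c=c_0+\beta\epsilon^2$ and
\[
R(x)=\frac{3s\beta}{\nu}\,\epsilon^2\sech^2\frac{\epsilon x}{2}+o(\epsilon^2),\qquad
\Theta(x)=\frac{6\beta}{\nu}\,\epsilon\tanh\frac{\epsilon x}{2}+o(\epsilon).
\]

(b) If $\rho<\rho_c$, there are two solitons with $c=c_1+\beta_1\epsilon^2$ and
\[
R(x)=\pm\epsilon\sqrt{8\beta_1/\Gamma}\,\sech(\epsilon x)\cos(Q_1x)+o(\epsilon),
\]
where $\Gamma>0$ depends only on $(k,\rho)$.

The errors are uniform in $x$.
\end{theorem}

The pulse in (a) is dark if $\nu<0$, and antidark (a hump on the background) if $\nu>0$.

Applying the theorem to $-k$ and reflecting the lattice gives solitons that move to the left. The theorem excludes only $\beta=0$ and $\nu=0$, and $\nu$ cannot vanish for both signs of $p$. Both directions are therefore excluded only if $p=0$ and $s^2=12$, or if $s|p|=6m^2$ and $s^2=60m^2$. Hence {\it every plane wave in the dark region carries solitons}, except possibly for
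\[
(k,\rho)=(0,6)\qquad\text{and}\qquad\tan k=\pm\sqrt{3/5},\quad \rho=30\cos k .
\]

To prove the theorem we seek $w(n)=R(n-ct)$ and $w(n+\frac12)=V(n+\frac12-ct)$, with $\Phi=(R,V)^T$ even. The map $H'$ acts on such pairs of functions by the same formulas as on sequences, and it preserves evenness. Let $S$ be the average over $[x-\frac12,x+\frac12]$, whose symbol is $2\sigma/Q$. It suffices to solve
\begin{equation}\label{tw}
c\,\Phi=SKH'(\Phi).
\end{equation}
Indeed, differentiation gives Eq.~(\ref{ham}). If $c\Theta'$ is the first component of $H'(\Phi)$ and $\Theta(0)=0$, then $\Theta(x+\frac12)-\Theta(x-\frac12)=V(x)$, so (\ref{sol}) solves Eq.~(\ref{dnls}). We write Eq.~(\ref{tw}) as
\begin{equation}\label{fix}
\Phi=\mathcal G_cN(\Phi),\qquad
\mathcal G_c(Q)=\frac{2\sigma}{Q}\sum_\pm\frac{\Pi_\pm(Q)K}{c-\Omega_\pm(Q)/Q}.
\end{equation}

\subsection{Pulses: proof of part (a)}

Put $\Phi(x)=\epsilon^2F(y)$, $y=\epsilon x$ and $Q=\epsilon q$. Let $X^j$ be the space of even $F$ with $\cosh(y/2)F\in H^j(\mathbb R)$.

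Consider the strip $|\mathrm{Im}\,q|\le\frac12$. For small $Q$,
\[
c-\Omega(Q)/Q=\beta(\epsilon^2+Q^2)+O(Q^4),\qquad
\mathrm{Re}(\epsilon^2+Q^2)\ge\tfrac12(\epsilon^2+|Q|^2).
\]
For the remaining $Q$, and for all $Q$ on the other branch, the denominators in (\ref{fix}) are bounded away from zero. This follows from Lemma~\ref{L1}(a), because $\Omega_\pm(Q)/Q$ is the mean of $\Omega_\pm'$ over $[0,Q]$. In addition, $\mathcal G_c=O(1/Q)$ at infinity. Hence
\[
(1+|q|)\left|\epsilon^2\mathcal G_c(\epsilon q)-\frac{\bm e\bm e^T}{2s\beta(1+q^2)}\right|\to0
\]
uniformly in the strip. The corresponding operators converge in norm from $X^0$ to $X^1$.

Let $M$ be the tensor of third derivatives of $h(r,u,r)$ at zero. Then
\begin{equation}\label{nu}
\bm e\cdot M[\bm e,\bm e]=6sm-2\rho p=2s\nu .
\end{equation}
A shift by $O(\epsilon)$ differs from the identity by $O(\epsilon)$ as a map from $X^1$ to $X^0$. Thus $\epsilon^{-4}N(\Phi)\to\frac12M[F,F]$ in $X^0$, together with its derivative in $F$, uniformly on bounded sets of $X^1$. The limit of Eq.~(\ref{fix}) is $F=\bm eA$ with $\beta(A-A'')=\nu A^2/2$. It has the solution
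\[
A_0(y)=(3\beta/\nu)\sech^2(y/2).
\]

The linearized limit equation is the identity minus a compact operator. It is injective, because the kernel of $1-\partial_y^2-3\sech^2(y/2)$ is spanned by the odd function $A_0'$. The contraction principle gives a solution $F\to\bm eA_0$ in $X^1$. This proves (a); the formula for $\Theta$ follows from $L(0)\bm e=c_0K\bm e$.

The same contraction gives local uniqueness among even $H^1$ functions. If we vary $c$ while holding the scaling and the weight fixed, the implicit function theorem therefore shows that this family $\Phi_c$ is smooth in $c$. With Eq.~(\ref{tw}) we obtain, for $c$ near $c_0+\beta\epsilon^2$,
\begin{equation}\label{decay}
|\partial_c^i\partial_x^j\Phi_c(x)|\le C_{ij}(\epsilon)\,e^{-\epsilon|x|/2}.
\end{equation}

\subsection{Wave packets: proof of part (b)}

{\it Reduction.} We work with real even functions, normed by $\|\hat\Phi\|_{L^1}$. In this space $N=N_2+N_3+\dots$ is analytic near zero. Let $\mathcal P$ be the multiplier equal to $\Pi_+$ for $\big||Q|-Q_1\big|\le Q_1/4$ and to zero elsewhere, and put $\Phi_1=\mathcal P\Phi$.

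By Lemma~\ref{L1}(b), $(1-\mathcal P)\mathcal G_c$ is bounded and analytic for $c$ near $c_1$. So Eq.~(\ref{fix}) determines $\Phi-\Phi_1=O(\Phi_1^2)$ as an analytic function of $(\Phi_1,c)$. Since $\mathcal PN_2(\Phi_1,\Phi_1)=0$, the remaining equation is
\begin{equation}\label{red}
\Big(c-\frac{\Omega}{Q}\Big)\Phi_1=\mathcal PSK\Big\{N_3(\Phi_1,\Phi_1,\Phi_1)+2N_2\big(\Phi_1,\mathcal G_cN_2(\Phi_1,\Phi_1)\big)\Big\}+O(\Phi_1^4).
\end{equation}

The vector $\Phi_1$ is determined by its first component. We write this component as $\epsilon A(\epsilon x)e^{iQ_1x}+\mathrm{c.c.}$, with $\hat A$ real and cut off to $|q|\le Q_1/(4\epsilon)$. Near $Q_1$, the first component of the cubic term is a trilinear multiplier in $(A,A,\bar A)$ with a smooth real symbol. Define $\Gamma$ as the value of this symbol at $c=c_1$ and at the frequencies $(Q_1,Q_1,-Q_1)$. With $Q=Q_1+\epsilon q$, Eq.~(\ref{red}) becomes
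\[
\hat A=\frac{\epsilon^2\,\bm 1_{|q|\le Q_1/(4\epsilon)}}{c-\Omega(Q)/Q}\Big[\Gamma\,\widehat{|A|^2A}+O(\epsilon)\Big].
\]
The error and its derivative are $O(\epsilon)$ in $L^1$, for $\hat A$ in bounded sets of $L^1_1=L^1((1+|q|)dq)$. The prefactor converges to $1/[\beta_1(1+q^2)]$ in norm from $L^1$ to $L^1_1$. The limit equation is
\[
\beta_1(A-A'')=\Gamma|A|^2A .
\]

We show below that $\Gamma>0$. Then $A=\pm\sqrt{2\beta_1/\Gamma}\,\sech y$ are solutions. The linearization is again the identity minus a compact operator. Its decaying null functions are spanned by $A'$ and $iA$, which are excluded because their transforms are imaginary. The contraction principle gives the two profiles.

It remains to check their decay. Since $c>c_1$, the symbol $\mathcal G_c-SK/c$ is analytic and $O(Q^{-2})$ in a strip. So the kernel of $\mathcal G_c$ is $O(e^{-2\lambda|x|})$ for some $\lambda>0$. As $\Phi\to0$ at infinity and $N$ is at least quadratic, Eq.~(\ref{fix}) bounds $\sup_x|\Phi(x)|\min(e^{\lambda|x|},l)$ independently of $l$. Hence $\Phi$ decays exponentially.

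{\it A variational formula for $\Gamma$.} The same reduction applies to even functions of period $2\pi/Q_1$. It gives solutions of Eq.~(\ref{tw}) with
\begin{equation}\label{per}
R=2a\cos Q_1x+O(a^2),\qquad c=c_1+\Gamma a^2+O(a^3).
\end{equation}
We compute their velocity in a second way. Write
\[
\Psi=\sqrt{\rho+R}\,e^{i\Theta}=e^{i\kappa x}\sum_j\Psi_je^{ijQ_1x},
\]
where $\kappa$ is the mean of $\Theta'$. Put $d(q)=cq+2\cos(k+q)-2m$ and $g=d'(0)=c-2p$. Equation (\ref{dnls}) and the mean of the first component of Eq.~(\ref{tw}) give
\begin{equation}\label{bloch}
d(-i\partial_x)\Psi=R\Psi,\qquad\sum_jd'(\kappa+jQ_1)|\Psi_j|^2=\rho g .
\end{equation}
We have $d(\pm Q)=\pm d_o-d_e$, with $d_o=cQ-2p\sin Q$ and $d_e=4m\sigma^2$. At $c=c_1$, Lemma~\ref{L1}(b) says that $\alpha:=s/g$ lies in $(0,1)$ and that
\begin{equation}\label{ineq}
d_o\ge2|\sigma|\mu=\sqrt{d_e^2+2\rho d_e}\qquad(Q>0),
\end{equation}
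with equality only at $Q_1$. In particular $d(Q)\ne0$ for $Q\ne0$.

Let $r=\sum r_je^{ijQ_1x}$ be real, even and small in $L^2$, and let $c$ be near $c_1$. By perturbation of a simple eigenvalue, there is a unique small $\kappa(r,c)$ for which $d(\kappa-i\partial_x)-r$ has a periodic null function, and $\kappa(r,c)$ is analytic. The first-order perturbation formula and (\ref{bloch}) give $\rho g\,\delta\kappa=\overline{|\Psi|^2\delta r}$ at $r=R$, where the bar denotes the mean. Since $|\Psi|^2=\rho+R$, the function $R$ is a critical point of
\[
\mathcal F(r,c)=\overline{r^2/2+\rho r}-\rho g\,\kappa(r,c).
\]

To second order, $g\kappa=r_0+m\kappa^2+\sum_{j\ne0}r_j^2/d(jQ_1)$. Therefore
\[
\mathcal F=\tfrac12(1-\alpha^2)r_0^2+\sum_{j\ge1}\Big[1-\frac{2\rho d_e}{d_o^2-d_e^2}\Big]_{Q=jQ_1}r_j^2+O(r^3).
\]
By (\ref{ineq}), the coefficient of $r_1^2$ vanishes at $c=c_1$, and all the others are uniformly positive there. The former has a positive derivative in $c$. Minimizing locally over the $r_j$ with $j\ne1$ leaves an analytic function
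\[
f_1(c-c_1)r_1^2+f_2r_1^4+\dots,\qquad f_1>0,
\]
which is even in $r_1$ by translation through half a period. Comparing its critical points with (\ref{per}) gives $\Gamma=-2f_2/f_1$.

{\it The sign of $\Gamma$.} Since $f_2$ comes from a minimum, a trial function bounds it from above. Take $c=c_1$ and
\[
r=r_0+2a\cos Q_1x,\qquad r_0=(\lambda-1)a^2/\rho,
\]
where $\lambda$ is a free constant. Eliminating the harmonics $j\ne0$ gives
\[
d(\kappa)-r_0=\sum_\pm\frac{a^2}{d(\kappa\pm Q_1)-r_0-a^2/d(\pm2Q_1)}+O(a^6).
\]
At $Q_1$, equality and tangency in (\ref{ineq}) give $d_o^2=d_e^2+2\rho d_e$ and $d_od_o'=(d_e+\rho)d_e'$. With $d_\pm=d(\pm Q_1)$ and $Y=\rho/d_e$, these relations yield
\[
\sum_\pm\frac1{d_\pm}=\frac1\rho,\qquad
\sum_\pm\frac1{d_\pm^2}=\frac{1+Y}{\rho^2},\qquad
\sum_\pm\frac{d'(\pm Q_1)}{d_\pm^2}=\frac{d_e'}{d_od_e}=\frac{Ys^2\gamma}{\rho^2\mu}.
\]
Also $T_0=\sum_\pm1/[d_\pm^2\,d(\pm2Q_1)]\ge0$, because $0<d(Q)\le-d(-Q)$ for $Q>0$. Expanding, we find
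\[
g\kappa=r_0+\frac{a^2}{\rho}+m\kappa^2+a^2r_0\frac{1+Y}{\rho^2}-a^2\kappa\frac{Ys^2\gamma}{\rho^2\mu}+a^4T_0+O(a^6).
\]
Thus $g\kappa=\lambda a^2/\rho+O(a^4)$, and
\[
\frac{\rho^2\mathcal F}{a^4}=\frac{1-\alpha^2}{2}\lambda^2-\lambda\Big[2+Y\Big(1-\frac{\alpha\gamma s}{\mu}\Big)\Big]+\frac32+Y-\rho^3T_0+O(a^2).
\]
Choose $\lambda=2/(1-\alpha^2)$ and use $\gamma s/\mu\le1$. Then
\[
\rho^2f_2\le\frac32-\frac{2}{1-\alpha^2}+Y\Big(1-\frac{2}{1+\alpha}\Big)<-\frac12 .
\]
Hence $\Gamma>0$, and Theorem~\ref{T1} is proved. \hfill$\square$

\section{Absence of instability}

We first state the stability result and compare it with the conjecture of Ref.~\cite{Arevalo}. The proof then treats the linearized equation, the radiation, and the full dynamics.

Throughout this section $\beta>0$ and $\nu\ne0$. Let $\phi_{c,\xi}$ be the pulse centered at $\xi$. It equals $R(x-\xi)$ on $\mathbb Z$ and $V(x-\xi)$ on $\mathbb Z+\frac12$, and it satisfies
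\begin{equation}\label{prof}
c\,\partial_\xi\phi=\D H'(\phi).
\end{equation}
Its energy $E(c)=H(\phi_{c,\xi})$ does not depend on $\xi$. The Landau criterion is $s>2|p|$. It says that $L$ is positive definite.

\begin{theorem}\label{T2}
Let $\rho>\rho_c$, $\nu\ne0$ and $s>2|p|$. Fix a sufficiently small $\epsilon$, put $c_*=c_0+\beta\epsilon^2$, and let $c_0<\bar c<c_*$. There are $C,\delta_0>0$ with the following property. If $\delta=\|w(0)-\phi_{c_*,\xi_0}\|\le\delta_0$ for some $\xi_0$, then the solution of Eq.~(\ref{ham}) exists for all $t\ge0$, and there are $\xi(t)$ and $c_+$ such that
\begin{gather}
\sup_{t\ge0}\|w(t)-\phi_{c_*,\xi(t)}\|+|c_+-c_*|\le C\delta,\label{orb}\\
\lim_{t\to\infty}\frac{\xi(t)}{t}=c_+,\qquad
\lim_{t\to\infty}\|w(t)-\phi_{c_+,\xi(t)}\|_{\ell^2(x\ge\bar ct)}=0 .\label{asy}
\end{gather}
\end{theorem}

The inequality $\nu<0$ implies $\beta>0$. Using reflection when $k<0$, we obtain stable moving dark solitons for every $0<|k|<\pi/2$, provided that
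\[
\rho>\max\Big(\frac{18\cos^3k}{\sin^2k},\ \frac{2\sin^2k}{\cos k}\Big).
\]
For example, $\rho>3$ suffices at $k=\pi/3$. At $k=0$ there are stable antidark solitons for every $\rho>6$. So the conjectured instability of moving solitons fails, as a general principle, at every quasimomentum of the dark region. The theorem makes no claim about the particular approximate profiles simulated in Ref.~\cite{Arevalo}.

\subsection{Linear stability}

Put $\|v\|_\xi=\|e^{\epsilon(x-\xi)/4}v\|$ and $(\D^{-1}f)(x)=-\sum_{j\ge0}f(x-\frac12-j)$. Define
\[
\zeta_1=\D^{-1}\partial_\xi\phi=H'(\phi)/c,\qquad\zeta_2=\D^{-1}\partial_c\phi .
\]
By (\ref{decay}), these sequences and their derivatives in $(c,\xi)$ are bounded functionals for $\|\cdot\|_\xi$. Differentiating Eq.~(\ref{prof}) gives
\begin{equation}\label{adj}
c\,\partial_\xi\zeta_1=H''(\phi)\D\zeta_1,\qquad c\,\partial_\xi\zeta_2+\zeta_1=H''(\phi)\D\zeta_2 .
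\end{equation}

\begin{lemma}\label{L2}
Let $\epsilon$ be small and $c=c_*$. The matrix of products of $\zeta_1,\zeta_2$ with $\partial_\xi\phi,\partial_c\phi$ is invertible, and $E'(c)\ne0$. There are $C_\epsilon,\lambda_\epsilon>0$ such that, for every $\xi$, the solutions of $\dot v=\D H''(\phi_{c,\xi+ct})v$ with $\langle v(0),\zeta_i(c,\xi)\rangle=0$, $i=1,2$, satisfy
\[
\|v(t)\|_{\xi+ct}\le C_\epsilon e^{-\lambda_\epsilon t}\|v(0)\|_\xi\qquad(t\ge0).
\]
\end{lemma}

\noindent{\it Proof.} We show that the rescaled propagator converges in norm to that of KdV, and then count Floquet multipliers. Up to a lattice shift the equation has period $1/c$ in time, so it suffices to take $\xi=0$.

{\it Rescaling.} Let $Z=\epsilon(q+i/4)$. Define $T_\xi v\in L^2(\mathbb R;\mathbb C^2)$ by its Fourier transform
\[
\sqrt\epsilon\,\bm 1_{|q|\le\pi/\epsilon}\sum_xv(x)e^{-iZ(x-\xi)},
\]
with one component for each sublattice. This is band-limited interpolation in $y=\epsilon(x-\xi)$, and it is an isometry for $\|\cdot\|_\xi$.

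Let $\mathcal U(t)$ be the propagator, $\tau=\epsilon^3t$ and $U_\epsilon(\tau)=T_{ct}\,\mathcal U(t)T_0^*$. Then
\begin{equation}\label{duh}
U_\epsilon(\tau)=S_\epsilon(\tau)+\int_0^\tau S_\epsilon(\tau-\tau')D_\epsilon B_\epsilon(\tau')U_\epsilon(\tau')\,d\tau',
\end{equation}
where
\begin{gather*}
S_\epsilon(\tau)=\bm 1_{|q|\le\pi/\epsilon}\sum_\pm e^{\tau\lambda_\pm}\Pi_\pm(Z),\qquad
\lambda_\pm=i\epsilon^{-3}[cZ-\Omega_\pm(Z)],\\
D_\epsilon=-2i\epsilon^{-1}\sin(Z/2)K,\qquad
B_\epsilon=\epsilon^{-2}T_{ct}[H''(\phi_{c,ct})-L]T_{ct}^* .
\end{gather*}

{\it The free part.} Taylor expansion in $\mathrm{Im}\,Z$ gives
\[
\epsilon^3\,\mathrm{Re}\,\lambda_+=-\frac\epsilon4\Big[\frac{15}{16}\beta\epsilon^2+c_0-\Omega'(\epsilon q)+O\big(\epsilon^4(1+q^2)\big)\Big].
\]
By Lemma~\ref{L1}(a), $\mathrm{Re}\,\lambda_+\le-(1+q^2)/C$ for $|q|\le\pi/\epsilon$. In the same way $\mathrm{Re}\,\lambda_-\le-\epsilon^{-2}/C$. Consequently
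\[
\|S_\epsilon(\tau)\|\le C,\qquad\|S_\epsilon(\tau)D_\epsilon\|\le C\tau^{-1/2},
\]
uniformly in $\epsilon$. The symbols converge on bounded sets of $q$ and have uniform Gaussian bounds. So these two operators converge in norm, locally uniformly in $\tau>0$, to $S_0(\tau)$ and $-S_0(\tau)K\partial$, where
\[
\partial=\partial_y-\tfrac14,\qquad S_0(\tau)=e^{\tau\beta(\partial-\partial^3)}\Pi_+(0).
\]

{\it The potential.} The operator $\epsilon^{-2}[H''(\phi)-L]$ has finite range, and its coefficients are constant multiples of $A_0(y)$ up to a uniform error $o(1)$. Thus $B_\epsilon$ is uniformly bounded. With $B_0=A_0(y)M[\bm e,\cdot]$, we claim that for each fixed $l$
\[
\|\bm 1_{|q|\le l}(B_\epsilon-B_0)\|\to0\quad\text{uniformly in }\tau .
\]
To see this, apply the adjoint to a function with spectrum in $[-l,l]$. The shifts change this function by $O(\epsilon l)$ in norm and may be dropped. At an arbitrarily small cost, $A_0$ may be replaced by a band-limited Schwartz function. For small $\epsilon$ the product is then reproduced exactly by sampling and interpolation, which proves the claim.

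It follows that $S_\epsilon D_\epsilon B_\epsilon$ converges in norm for $\tau>\tau'$. Gronwall's inequality with the kernel $\tau^{-1/2}$, applied to Eq.~(\ref{duh}), shows that $U_\epsilon$ is bounded on bounded intervals and converges in norm, locally uniformly in $\tau>0$. The limit is norm continuous for $\tau>0$. By (\ref{nu}) it equals
\[
U_0(\tau)=e^{\tau\mathcal A}\,\Pi_+(0),\qquad
\mathcal A=\beta\partial\big[1-\partial^2-3\sech^2(y/2)\big].
\]

{\it Floquet multipliers.} We use the following theorem of Pego and Weinstein \cite{PW}. Let $0<a<1/\sqrt3$. In $L^2(e^{2ay}dy)$, zero is an isolated eigenvalue of $\partial_y[1-\partial_y^2-3\sech^2(y/2)]$ of algebraic multiplicity two, and the semigroup decays exponentially on the complementary spectral subspace. Taking $a=1/4$, we see that the spectrum of $U_0(1)$ consists of the double eigenvalue $1$ and a set inside a circle of radius $\vartheta<1$.

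Let $j$ be an integer nearest to $c/\epsilon^3$, and let $\mathcal M$ be $\mathcal U(j/c)$ followed by the shift back through $j$ sites. Then
\[
T_0\mathcal MT_0^*=U_\epsilon(\epsilon^3j/c)\to U_0(1).
\]
For small $\epsilon$, the spectrum of $\mathcal M$ therefore lies inside the same circle, apart from eigenvalues of total multiplicity two.

These eigenvalues are known. The solutions $\partial_\xi\phi$ and $\partial_c\phi+t\partial_\xi\phi$ form a Jordan chain of $\mathcal M$ at $1$. By (\ref{adj}), $\zeta_1$ and $\zeta_2$ span the corresponding subspace for the adjoint. So the matrix of products is invertible, and $\mathcal M$ has spectral radius at most $\vartheta$ on the annihilator of $\zeta_1,\zeta_2$. This gives the decay. Finally, $\langle\zeta_1,\partial_\xi\phi\rangle=0$, so $E'(c)=c\langle\zeta_1,\partial_c\phi\rangle\ne0$. \hfill$\square$

\subsection{The radiation}

From now on $s>2|p|$. We show that small waves cannot carry energy faster than sound. To do so we measure their energy in normal modes, through the operator
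\[
P=(\mu+2p\gamma K)^{1/2}\,\mathrm{diag}\big(\sqrt\mu/s,\ s/\sqrt\mu\big).
\]
Its first factor is the convolution on $\frac12\mathbb Z$ with the $4\pi$-periodic symbol $(\mu+2p\gamma)^{1/2}$. Both $P$ and $P^{-1}$ have real kernels that decay exponentially, at a rate depending only on $(k,\rho)$. Direct multiplication shows that $P^*P=L$, and that $P\D P^*$ is the convolution on $\frac12\mathbb Z$ with symbol $-i\Omega(Q)$.

Let $\chi=1+\tanh b(x-X(t))$, let $h_3$ be $h$ minus its quadratic part, and put
\[
I(u)=\tfrac12\langle\chi Pu,Pu\rangle+\sum_n\chi(n)\,h_3\big(u(n),u(n+\tfrac12),u(n+1)\big).
\]

\begin{lemma}\label{L3}
Let $\dot X\ge c'>c_0$ and $\dot u=\D H'(u)+f$. If $b>0$ and $\|u\|$ are sufficiently small, depending on $c'$, then $I(u)$ is comparable to $\|\chi^{1/2}u\|^2$, and
\[
\frac{dI}{dt}\le-\frac bC\,\|\sech(b(x-X))\,u\|^2+\langle I'(u),f\rangle .
\]
\end{lemma}

\noindent{\it Proof.} For small $b$, the operators $P^{\pm1}$ are uniformly bounded with the weights $\chi^{1/2}$ and $\chi_x^{1/2}$. This gives the first claim. The identity
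\begin{equation}\label{comm}
\chi(x)-\chi(x')=\sqrt{\chi_x(x)\chi_x(x')}\;\frac{\sinh b(x-x')}{b}
\end{equation}
shows that $[\chi,\D]$ and $[P^*,\chi]$ have the form $\chi_x^{1/2}O\chi_x^{1/2}$, with $O$ uniformly bounded. Moreover,
\[
I'(u)=\chi H'(u)+[P^*,\chi]Pu+O(\chi_xu^2),\qquad
\langle\chi H',\D H'\rangle=\tfrac12\langle H',[\chi,\D]H'\rangle,
\]
where the error term involves only neighboring sites. Hence the terms of $\langle I'(u),\D H'(u)\rangle$ of degree above two are at most $C\|u\|\,\|\chi_x^{1/2}u\|^2$.

Put $\tilde u=\chi_x^{1/2}Pu$. By (\ref{comm}), the quadratic term is
\[
\tfrac12\langle Pu,[\chi,-i\Omega]Pu\rangle=\tfrac12\big\langle\tilde u,\,b^{-1}\mathrm{Im}\,\Omega(Q+ib)\,\tilde u\big\rangle\le\tfrac12(c_0+Cb^2)\|\tilde u\|^2,
\]
where we used Lemma~\ref{L1}(a). The motion of $\chi$ contributes at most $-c'(\frac12-C\|u\|)\|\tilde u\|^2$. Adding these bounds proves the lemma. \hfill$\square$

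\subsection{Proof of Theorem \ref{T2}}

Constants may now depend on $\epsilon$. Fix $c'\in(c_0,\bar c)$, and take $b\le\epsilon/4$ as in Lemma~\ref{L3}.

{\it Decomposition.} Following Ref.~\cite{Miz}, let $z$ solve Eq.~(\ref{ham}) with $z(0)=w(0)-\phi_{c_*,\xi_0}$. Since $L$ is positive, conservation of $H$ makes $z$ global, with $\|z\|\le C\delta$. Since $H'$ is Lipschitz and has finite range, Gronwall's inequality keeps $w-z$ in the weighted space. Write
\begin{equation}\label{dec}
w=\phi_{c(t),\xi(t)}+z+v,\qquad\langle v,\zeta_1(c,\xi)\rangle=\langle v,\zeta_2(c,\xi)\rangle=0,
\end{equation}
with $v(0)=0$. By Lemma~\ref{L2} and the implicit function theorem, this decomposition continues, with $c$ and $\xi$ of class $C^1$, as long as
\begin{equation}\label{boot}
\|v\|+\|v\|_\xi+|c-c_*|\le\eta .
\end{equation}
Here $\eta$ is a small constant and $\delta\ll\eta$. We work on the maximal interval where (\ref{boot}) holds.

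Put $\|z\|_{\rm loc}=\|\sech(b(x-\xi))z\|$ and $\mathfrak m=\dot c\,\partial_c\phi+(\dot\xi-c)\partial_\xi\phi$. Then
\begin{gather}
\dot v=\D H''(\phi)v+\D\mathcal R-\mathfrak m,\label{veq}\\
\mathcal R=[H'(\phi+z+v)-H'(\phi+z)-H''(\phi)v]+[H'(\phi+z)-H'(\phi)-H'(z)].\nonumber
\end{gather}
The first bracket is bounded by $C(|z|+|v|)|v|$ and the second by $C|\phi||z|$, with the factors taken at neighboring sites. When we differentiate the constraints in (\ref{dec}), the terms linear in $v$ cancel by (\ref{adj}). With (\ref{decay}) and Lemma~\ref{L2} this gives
\begin{equation}\label{mod}
|\dot c|+|\dot\xi-c|\le C\|\mathcal R\|_\xi\le C\big(\eta\|v\|_\xi+\|z\|_{\rm loc}\big).
\end{equation}
In particular $\dot\xi\ge(c_*+\bar c)/2$. Lemma~\ref{L3}, with $X=\xi$ and $f=0$, then yields
\begin{equation}\label{zloc}
\int\|z\|_{\rm loc}^2\,dt\le C\delta^2 .
\end{equation}

{\it The weighted norm.} Choose $T$ with $C_\epsilon e^{-\lambda_\epsilon T}\le1/4$. On an interval $[t_0,t_0+T]$, replace $(c,\xi)$ in the first term of (\ref{veq}) by $(c_*,\,\xi(t_0)+c_*(t-t_0))$. This changes the operator and the norms by $O(\eta)$. Also, $v(t_0)$ satisfies the constraints for $c_*$ up to $O(\eta\|v(t_0)\|_\xi)$.

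Take $\eta$ small, depending on $T$. Lemma~\ref{L2}, Duhamel's formula and (\ref{mod}) give
\[
\|v(t)\|_{\xi(t)}\le C'\|v(t_0)\|_{\xi(t_0)}+C\int_{t_0}^{t}\|z\|_{\rm loc}\,dt'
\qquad(t_0\le t\le t_0+T),
\]
where $C'$ is bounded and can be taken equal to $1/2$ at $t=t_0+T$. We iterate from $v(0)=0$ and use (\ref{zloc}). With $\mathcal N=\|v\|_\xi+\|z\|_{\rm loc}$, the result is
\begin{equation}\label{N}
\sup_t\mathcal N^2+\int\mathcal N^2dt\le C\delta^2 .
\end{equation}

{\it The energy norm.} Let $u=z+v$, so that $\|e^{-\epsilon|x-\xi|/4}u\|\le C\mathcal N$. Because $L$ is positive and $\phi$, $u$ are small, the quantity
\[
\mathcal K=H(w)-E(c)-\langle H'(\phi),u\rangle
\]
is comparable to $\|u\|^2$. Equations (\ref{ham}) and (\ref{prof}) give
\[
\dot{\mathcal K}=c\big\langle\partial_\xi\phi,\,H'(\phi+u)-H'(\phi)-H''(\phi)u\big\rangle-\langle H''(\phi)\mathfrak m,u\rangle .
\]
By (\ref{decay}) and (\ref{mod}), $|\dot{\mathcal K}|\le C\mathcal N^2$. So (\ref{N}) implies $\|u\|\le C\delta$. Conservation of $H(w)$ then gives $|E(c)-E(c_*)|\le C\delta$, and $E'(c_*)\ne0$ gives $|c-c_*|\le C\delta$.

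The left side of (\ref{boot}) is therefore at most $C\delta<\eta$. Hence the solution and all these estimates extend to every $t\ge0$.

{\it Convergence.} The sequence $u$ solves $\dot u=\D H'(u)+f$, with
\[
f=\D[H'(\phi+u)-H'(\phi)-H'(u)]-\mathfrak m,\qquad\|e^{\epsilon|x-\xi|/4}f\|\le C\mathcal N .
\]
For small $\epsilon$ the kernel of $P$ decays faster than $e^{-\epsilon|x|/4}$. Thus $|\langle I'(u),f\rangle|\le C\mathcal N^2$, wherever $\chi$ is centered. Lemma~\ref{L3} with $X=x_0+c't$ gives
\[
I(u(t))\le I(u(t_1))+C\int_{t_1}^\infty\mathcal N^2dt'\qquad(t\ge t_1).
\]
The right side becomes arbitrarily small if we take first $t_1$ and then $x_0$ large. Since $\bar c>c'$, it follows that $\|u(t)\|_{\ell^2(x\ge\bar ct)}\to0$.

As $\xi(t)-\bar ct\to\infty$, we also get $\langle H'(\phi),u\rangle\to0$. The quantity $\mathcal K$ converges, because its derivative is integrable. So $E(c(t))$ converges, and $c(t)$ has a limit $c_+$. Finally, $\dot\xi-c$ is square integrable by (\ref{mod}) and (\ref{N}), so $\xi(t)/t\to c_+$. This proves (\ref{orb}) and (\ref{asy}). \hfill$\square$

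\section{Conclusions}

We have shown that exact moving solitons of the cubic DNLSE exist on every plane wave of the dark region, with at most three exceptions. They form continuous families and have no radiating tails. Their velocity exceeds every phonon phase velocity in their direction of motion, which is possible because the lattice band is bounded.

Above the density $\rho_c$ the pulses also exceed every group velocity. Under the Landau criterion, a perturbed pulse leaves the perturbation behind and converges to a nearby pulse. Thus neither nonintegrability nor the existence of solitons forces the instability conjectured in Ref.~\cite{Arevalo}.

The results concern solitons of small amplitude, and the size of the admissible perturbations depends on that amplitude. They leave open the three exceptional backgrounds, the stability of the wave packets, and the nonlinear stability of the pulses when the Landau criterion fails. In the last case the linear estimate of Lemma~\ref{L2} still holds.

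\end{document}
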